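\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\radii}{\mathcal{R}}
\newcommand{\Ser}{\mathfrak{S}}
\newcommand{\Int}{\mathfrak{J}}
\newcommand{\wnorm}[1]{\|#1\|_{\mathrm W}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{Magyar}{Magyar}
\newtheorem*{Birch}{Birch's lemma}
\newtheorem*{AF}{The Approximation Formula}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Maximal functions for forms of subexponential rank]{Discrete maximal functions for forms in subexponentially many variables}
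\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Magyar's maximal and pointwise ergodic theorems for the lattice points on the level sets $F(x)=\lambda$ of a form of degree $k$ require more than $(k-1)2^k$ variables. We prove such theorems for every form of large degree $k$ and Birch rank at least $k^{8\sqrt k}$. They hold for $p>200k^2$ along all levels outside a fixed exceptional set with a power saving, and for $p$ close to $1$ along thin sets of these levels. The main tool is an Approximation Formula whose error term is the sum of a kernel of small mass and a kernel with an extremely small Fourier transform. Its proof applies Weyl differencing only to polynomials of degree $O(\sqrt k\log k)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\Z[x_1,\dots,x_d]$ be a form of degree $k\ge2$. Its \emph{Birch rank} is
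\[
B:=d-\dim\{x\in\C^d:\nabla F(x)=0\},
\]
so that $B=d$ when $F$ is nonsingular. Fix $w\in C_c^\infty(\R^d)$ with $0\le w\le1$. To a level $\lambda\in\N$ we attach the radius $r=\lambda^{1/k}$ and the \emph{average}
\begin{equation}\label{eq:average}
A_\lambda f(y):=r^{k-d}\sum_{x\in\Z^d:\,F(x)=\lambda}w(x/r)f(y-x).
\end{equation}
When $F$ is positive definite, one takes $w=1$ on $\{F=1\}$ and the cutoff disappears. The \emph{maximal function} over a set $\radii\subset\N$ is
\[
M_\radii f:=\sup_{\lambda\in\radii}|A_\lambda f|.
\]
Following Hughes \cite{Hug2}, we say that $\radii$ has \emph{density-parameter at most $\delta$} if it contains $O(R^\delta)$ levels of radius at most $R$. Every set has density-parameter at most $k$.

Given a measure preserving action $(T^x)_{x\in\Z^d}$ on a probability space $X$, we define $A_\lambda f(\omega)$ by putting $f(T^{-x}\omega)$ in place of $f(y-x)$ in \eqref{eq:average}. The action is \emph{fully ergodic} if $q\Z^d$ acts ergodically for every $q\in\N$.

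\subsection{Previous results}

For sums of $d\ge5$ squares, Magyar, Stein and Wainger \cite{MSW} showed that $M_\N$ is bounded on $\ell^p(\Z^d)$ exactly when $p>\frac d{d-2}$. Magyar \cite{Mag} treated general forms by Birch's version \cite{Bir} of the circle method. The formulation with a cutoff is from \cite[Theorem B]{CH}.

\begin{Magyar}
Suppose that $B>(k-1)2^k$, and let $\Gamma$ be an arithmetic progression on which $A_\lambda1\eqsim1$. Then $M_\Gamma$ is bounded on $\ell^2(\Z^d)$.
\end{Magyar}

For positive forms Magyar also proved that the normalized averages of $f\in L^2(X)$ converge almost everywhere to $\int f$ when the action is fully ergodic.

Hughes \cite{Hug1,Hug2} took up the problem of sharpening these results, and reduced the dimension to a polynomial in $k$ for the $k$-spheres $\sum|x_i|^k=\lambda$. Anderson, Cook, Hughes and Kumchev \cite{ACHK} then reached $d\gtrsim k^2$. These arguments factor the relevant exponential sum into one-dimensional Weyl sums, which is not possible for a general form. The later work on general forms, including the lacunary and sparse estimates of \cite{CH,BCSS}, keeps Birch's exponential hypothesis.

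That hypothesis comes from Weyl differencing, each step of which halves the saving in the exponent. For the problem of counting the zeros of $F$, it was relaxed to $B\ge(k-\frac12\sqrt k)2^k$ by Browning and Prendiville \cite{BrP}, and recently to $B\ge2^{k+1}-3$ by Diao and Wurzinger \cite{DW}. Over function fields with a large constant field, Hase-Liu \cite{HL} needs only quadratically many variables. His proof uses cohomological estimates on the minor arcs that have no counterpart over $\Z$.

\subsection{Summary of results}

We show that a subexponential rank is enough once a thin set of levels is removed. Throughout, $k_0$ is a sufficiently large absolute constant, and we assume that
\begin{equation}\label{eq:rank}
k\ge k_0\qquad\text{and}\qquad B\ge k^{8\sqrt k}.
\end{equation}

\begin{theorem}\label{thm:max}
Assume \eqref{eq:rank}. There is a set $\good\subset\N$, depending only on $F$ and $w$, such that
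\begin{equation}\label{eq:exceptional}
\#\{\lambda\le\Lambda:\lambda\notin\good\}\lesssim\Lambda^{1-1/(200k^2)}
\end{equation}
and $M_\good$ is bounded on $\ell^p(\Z^d)$ for all $p>200k^2$. More generally, if $\radii\subset\good$ has density-parameter at most $\delta\le k$, then $M_\radii$ is bounded on $\ell^p(\Z^d)$ for
\begin{equation}\label{eq:range}
p>\max\{1+1/k,\ 200k\delta\}.
\end{equation}
\end{theorem}

Let $\Ser(\lambda)$ and $\Int$ be the singular series and singular integral, defined in \eqref{eq:singular}.

\begin{theorem}\label{thm:erg}
Let $\good$, $\radii$ and $p$ be as in Theorem~\ref{thm:max}, with $p$ satisfying \eqref{eq:range}. For every fully ergodic action and every $f\in L^p(X)$,
\[
A_\lambda f-\Ser(\lambda)\,\Int\int_Xf\longrightarrow0\quad\text{almost everywhere as $\lambda\to\infty$ in $\radii$.}
\]
For constant functions one has the more precise estimate
\begin{equation}\label{eq:count}
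A_\lambda1=\Ser(\lambda)\,\Int+O(\lambda^{-1/(200k^2)})\qquad(\lambda\in\good).
\end{equation}
\end{theorem}

The set $\good$ does not depend on the action, the function or the point. We record two special cases, the first of which is in Magyar's original setting.

\begin{corollary}\label{cor:definite}
Let $F$ be a nonsingular positive definite form of degree $k\ge k_0$ in $d\ge k^{8\sqrt k}$ variables, and let $S_\lambda=\{x\in\Z^d:F(x)=\lambda\}$. There is a subset $\Gamma'$ of relative density one in an arithmetic progression such that, for every fully ergodic action and every $f\in L^p(X)$ with $p>200k^2$,
\[
\lim_{\Gamma'\ni\lambda\to\infty}\frac1{\#S_\lambda}\sum_{x\in S_\lambda}f(T^{-x}\omega)=\int_Xf\quad\text{for almost every }\omega.
\]
\end{corollary}

\begin{corollary}\label{cor:lacunary}
Assume \eqref{eq:rank}. If $\radii\subset\good$ is lacunary, then the conclusions of Theorems~\ref{thm:max} and \ref{thm:erg} hold for all $p>1+1/k$.
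\end{corollary}

\begin{remark}
In comparison with Magyar's theorem we gain in the dimension, but we lose the exceptional levels and, for the full set $\good$, the exponents $2\le p\le200k^2$. For diagonal forms the results of \cite{Hug2,ACHK} are stronger than ours.
\end{remark}

As in \cite{Hug2}, we approximate each single average by a main term and use the union bound on the error terms. There are about $N^k$ levels of radius comparable to $N$. So, in whichever $\ell^p$ one works, a bound on the Fourier transforms of the errors is of no use unless it saves $N^{k/2}$. We cannot prove such a bound under \eqref{eq:rank}. We show instead that for most levels the error becomes this small, and indeed much smaller, after a kernel of mass $N^{-1/(200k)}$ has been subtracted from it. When $p$ is large the subtracted kernels also survive the union bound.

By duality, this amounts to testing the graph of $F$ against bounded functions of polynomially large Wiener norm. To do so we restrict $F$ to parallel planes of dimension about $2\sqrt k$. Nearly all coefficients of the restricted polynomial are forms of degree $O(\sqrt k\log k)$ in the base point, and for these Weyl differencing is affordable. The remaining coefficients are discarded by positivity. The resulting loss is recovered by testing at so many points of the plane that their number far exceeds the number of discarded coefficients.

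Several ingredients are borrowed. Shifting the variable and taking a high moment over the Taylor coefficients is Vinogradov's idea; see \cite[Chapter 5]{Vau}. Obtaining a decomposition from the Hahn--Banach theorem is a technique described by Gowers \cite{Gow}. The treatment of the main term follows \cite{MSW,Mag}, and Lemma~\ref{lem:sublevel} uses a determinant in the manner of Bombieri and Pila \cite{BoP}.

\subsection{Outline of the paper}

Section~\ref{sec:approx} contains the Approximation Formula and its proof. Section~\ref{sec:main} deals with the main term and the major arcs, and uses only definitions from Section~\ref{sec:approx}. The theorems and corollaries are deduced in Section~\ref{sec:proofs}. In Section~\ref{sec:ranges} we check the numerical conditions that lead to \eqref{eq:rank} and discuss what remains open.

\subsection{Notations}

We write $e(t)=e^{2\pi it}$ and $[H]=\{1,\dots,H\}$. The distance from $t$ to $\Z$ is $\|t\|$, and $\E$ denotes an average over a finite set. For a vector, $|x|$ is the sup norm; for a multi-index, $|\alpha|$ is the sum of the entries. Constants implied by $\lesssim$, $\eqsim$ and $O(\cdot)$ may depend on $F$, $w$ and other fixed data. Convolution operators are identified with their kernels, and $\widehat f(\xi)=\sum_xf(x)e(x\cdot\xi)$. A starred sum runs over reduced residues $a$ modulo $q$.

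If $g(x)=\int_{\T^d}e(x\cdot\xi)\,d\rho(\xi)$ for a complex measure $\rho$, then the \emph{Wiener norm} $\wnorm g$ is the total variation of $\rho$. It is submultiplicative, and invariant under translation and conjugation.

The letter $N$ denotes a large power of $2$. When a level $\lambda$ is given, $N$ is determined by $N\le r<2N$. We put
\[
\gamma:=\frac1{200k},\qquad Q:=N^{1/k^2},\qquad K:=\frac{B-1}{12k}\ge k^{20}.
\]

\section{The Approximation Formula for almost every average}\label{sec:approx}

Fix a smooth even function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. For $D\ge1$ and $V>4D^2$, define a function on $\T$ by
\[
\chi_{D,V}(t):=\sum_{a/q\in\mathbb Q,\ q\le D}\chi\big(V(t-a/q)\big),
\]
where the fractions are reduced. The summands have disjoint supports. Let $\Pi_{D,V}$ be the operator on $\Z$ with multiplier $\chi_{D,V}$. It is a contraction on $\ell^2(\Z)$, and its kernel has $\ell^1$ norm $O(D^2)$ and sup norm $O(D^2/V)$. On functions of $(\lambda,x)\in\Z\times\Z^d$ it always acts in the variable $\lambda$.

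Let $\chi_0$ and $\Pi_0$ correspond to $D=Q$ and $V=N^k/Q$. For large $\lambda$, our main term is the kernel
\begin{equation}\label{eq:mainterm}
C_\lambda(x):=r^{k-d}w(x/r)\int_\T\chi_0(t)\,e\big(t(F(x)-\lambda)\big)\,dt.
\end{equation}

\begin{AF}
For all but $O(N^{k-\gamma})$ of the integers $\lambda\in[N^k,(2N)^k)$ there are $E'_\lambda,E''_\lambda\in\ell^1(\Z^d)$ such that
\begin{equation}\label{eq:AF}
A_\lambda=C_\lambda+E'_\lambda+E''_\lambda,\qquad\|E'_\lambda\|_{\ell^1}\le N^{-\gamma},\qquad\|\widehat{E''_\lambda}\|_{L^\infty}\le N^{-k^4}.
\end{equation}
\end{AF}

It is the dual form of the following estimate.

\begin{proposition}\label{prop:test}
Fix $C_0\ge1$. Let $\phi:\Z\times\Z^d\to\C$ be supported where $|\lambda|\le(2N)^k$ and $|x|\le C_0N$. Suppose that $|\phi|\le1$ and $\wnorm{\phi(\lambda,\cdot)}\le N^{k^4}$ for every $\lambda$. Then
\[
\Big|\sum_{x\in\Z^d}(\phi-\Pi_0\phi)(F(x),x)\Big|\lesssim N^{d-2\gamma}.
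\]
\end{proposition}

We begin with the duality argument. The rest of the section proves the proposition, using one estimate from Section~\ref{sec:main}, which we state now.

\begin{lemma}[Major arc estimate]\label{lem:major}
Fix $w_1\in C_c^\infty(\R^d)$. If $(a,q)=1$, $u\in\R$ and $h:=q(1+|u|)\le N^{1/2}$, then uniformly in $\xi$,
\[
\Big|\sum_{x\in\Z^d}w_1(x/N)\,e\big((a/q+uN^{-k})F(x)+x\cdot\xi\big)\Big|\lesssim N^dh^{-K}.
\]
\end{lemma}

\subsection{Deduction of the Approximation Formula from Proposition~\ref{prop:test}}

For $E\in\ell^1(\Z^d)$ put
\[
\|E\|_*:=\inf\big\{\|E'\|_{\ell^1}+N^{k^4}\|\widehat{E''}\|_{L^\infty}:E=E'+E'',\ E',E''\in\ell^1\big\}.
\]
By the Hahn--Banach theorem, for each $\lambda$ there is $g_\lambda\in\ell^\infty(\Z^d)$ such that $|\sum_xE(x)g_\lambda(x)|\le\|E\|_*$ for all $E$, and
\[
\sum_x(A_\lambda-C_\lambda)(x)g_\lambda(x)=\|A_\lambda-C_\lambda\|_*.
\]
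Taking $E''=0$ gives $|g_\lambda|\le1$. Taking $E'=0$ and using the Riesz representation theorem gives $\wnorm{g_\lambda}\le N^{k^4}$.

Let $\phi(\lambda,x)=(r/N)^{k-d}w(x/r)g_\lambda(x)$ for $N^k\le\lambda<(2N)^k$, and let $\phi=0$ otherwise. Fourier inversion on $\R^d$ shows that $\wnorm{w(\cdot/r)}\lesssim1$, so Proposition~\ref{prop:test} applies to a constant multiple of $\phi$. Thus
\[
\sum_{N^k\le\lambda<(2N)^k}\|A_\lambda-C_\lambda\|_*=N^{k-d}\sum_x(\phi-\Pi_0\phi)(F(x),x)\lesssim N^{k-2\gamma}.
\]
Hence $\|A_\lambda-C_\lambda\|_*<N^{-\gamma}$ with $O(N^{k-\gamma})$ exceptions. \qed

\subsection{A comparison lemma for Taylor coefficients}

Put
\[
m:=\lceil2\sqrt k\rceil,\qquad\mu:=m+24,\qquad\kappa:=\lceil7\sqrt k\log k\rceil,\qquad j:=k-3,
\]
\[
M:=\binom{k+\mu}{\mu},\qquad M_0:=\binom{k-\kappa-1+\mu}{\mu},\qquad M_1:=\binom{j+m}{m}.
\]
Here $M_0$ counts the monomials of degree less than $k-\kappa$ in $\mu$ variables, and $M_1$ counts those of degree at most $j$ in $m$ variables. We check in Section~\ref{sec:ranges} that \eqref{eq:rank} implies
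\begin{equation}\label{eq:numerics}
120kM_0\le M_1\qquad\text{and}\qquad B\ge k^72^\kappa M^3.
\end{equation}

Given $y=(y_1,\dots,y_\mu)\in(\Z^d)^\mu$, write $z\cdot y=\sum z_ly_l$ and
\[
F_x(z):=F(x+z\cdot y)=\sum_{|\alpha|\le k}c_\alpha(x)z^\alpha.
\]
The coefficient $c_\alpha$ is an integral form of degree $k-|\alpha|$.

\begin{lemma}\label{lem:generic}
One can choose $y$ so that, for each $0\le i\le k-2$, the set of $x\in\C^d$ at which the vectors $\nabla c_\alpha(x)$, $|\alpha|=i$, are linearly dependent has codimension at least $B-M$.
\end{lemma}

\begin{proof}
Let $y$ be a complex variable. For a nonzero vector $\Theta=(\Theta_\alpha)_{|\alpha|=i}$, the set
\[
\mathcal V_\Theta=\Big\{(x,y):\sum_\alpha\Theta_\alpha\nabla_xc_\alpha=0\Big\}
\]
is a cone. On the linear subspace $y_1=t_1x,\dots,y_\mu=t_\mu x$ we have $(\nabla F)(x+z\cdot y)=(1+z\cdot t)^{k-1}\nabla F(x)$. On this subspace the equations of $\mathcal V_\Theta$ therefore read
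\[
\Big(\sum_\alpha\frac{(k-1)!}{\alpha!\,(k-1-i)!}\Theta_\alpha t^\alpha\Big)\nabla F(x)=0.
\]
Choose $t$ so that the bracket is nonzero. Then $\mathcal V_\Theta$ meets the subspace in codimension $B$. Every component of $\mathcal V_\Theta$ contains the origin, so $\mathcal V_\Theta$ has codimension at least $B$.

As $\Theta$ ranges over a projective space of dimension less than $M$, the union of the $\mathcal V_\Theta$ is a closed set of codimension at least $B-M$. The same bound holds for its fibres over a nonempty Zariski open set of $y$. The intersection over $i$ of these open sets contains an integer point.
\end{proof}

Fix such a $y$. Let $\Omega$ be the set of $x\in\Z^d$ with $|x|\le(C_0+\sum|y_l|)N$. We use the following form of Weyl's inequality.

\begin{Birch}[{\cite[Lemmas 2.1--3.3 and 4.3]{Bir}}]
Let $f_1,\dots,f_R$ be integral forms of degree $\ell\ge2$ whose gradients are linearly dependent only on a set of codimension at least $B'$. Fix $0<\vartheta\le1$ and $\epsilon>0$. Let $\theta\in\T^R$, and let $g$ be a real polynomial of degree less than $\ell$. Then either
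\[
\big|\E_{x\in\Omega}\,e(\theta\cdot f(x)+g(x))\big|\lesssim N^{\epsilon-2^{1-\ell}B'\vartheta},
\]
or there is an integer $1\le q\lesssim N^{R(\ell-1)\vartheta}$ with $\|q\theta_i\|\lesssim N^{R(\ell-1)\vartheta-\ell}$ for all $i$. The constants do not depend on $\theta$ or $g$.
\end{Birch}

Birch takes $g=0$. His proof starts with $\ell-1$ differencing steps, which turn $g$ into a constant, so it applies without change; compare \cite{BHB}.

Choose $C_1\ge1$ so that $|c_\alpha|\le C_1N^{k-|\alpha|}$ on $\Omega$, and let
\[
\mathcal P:=\Big\{\sum_{|\alpha|\le k-2}b_\alpha z^\alpha:b_\alpha\in\Z,\ |b_\alpha|\le C_1N^{k-|\alpha|}\Big\}.
\]
Let $F_x^+$ be the part of $F_x$ of degree at least $k-1$ in $z$. Then $F_x-F_x^+\in\mathcal P$ for $x\in\Omega$. The next lemma replaces this polynomial by a random element of $\mathcal P$ independent of $x$.

\begin{lemma}[Comparison lemma]\label{lem:compare}
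Let $A=k^5M$. Suppose that $\Psi:\Z[z]\times\Z^d\to[0,\infty)$ satisfies $\wnorm{\Psi(P,\cdot)}\le N^A$ for every $P$. Then
\[
\E_{x\in\Omega}\Psi(F_x,x)\lesssim N^{kM_0+k}\max_{x\in\Omega}\E_{P\in\mathcal P}\Psi(P+F_x^+,x)+N^{-A}.
\]
\end{lemma}

\begin{proof}
For $0\le i\le k-1$, let $\Psi_i(x)$ be the average of $\Psi(P,x)$ over the polynomials $P$ whose coefficients with $|\alpha|<i$ range as in $\mathcal P$, and whose other coefficients are $c_\alpha(x)$. Thus $\Psi_{k-1}(x)$ is the average on the right side. Since $\Psi\ge0$,
\begin{equation}\label{eq:discard}
\Psi(F_x,x)\lesssim N^{kM_0}\Psi_{k-\kappa}(x)\qquad(x\in\Omega).
\end{equation}
It is therefore enough to prove, for $k-\kappa\le i\le k-2$, that
\begin{equation}\label{eq:step}
\E_\Omega\Psi_i\lesssim N\,\E_\Omega\Psi_{i+1}+N^{kM-2A}.
\end{equation}

Let $c=(c_\alpha)_{|\alpha|=i}$. This is a system of $R\le M$ forms of degree $\ell=k-i\in[2,\kappa]$. Let $\mathfrak M\subset\T^R$ be the set on which the second alternative of Birch's lemma holds, with $\vartheta=1/(2kM^2)$. Its measure satisfies
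\[
|\mathfrak M|\lesssim N^{R(R+1)(\ell-1)\vartheta-\ell R}\le N^{1-\ell R}.
\]
By \eqref{eq:numerics} we have $2^{1-\ell}(B-M)\vartheta\ge3A+1$. So Lemma~\ref{lem:generic} and Birch's lemma give
\begin{equation}\label{eq:weyl}
\big|\E_{x\in\Omega}\,e(\theta\cdot c(x)+g(x))\big|\lesssim N^{-3A}\qquad(\theta\notin\mathfrak M,\ \deg g<\ell).
\end{equation}

For $b\in\Z^R$ with $|b|\le C_1N^\ell$, define $\Psi_{i,b}$ in the same way as $\Psi_i$, but with $b$ in place of $c(x)$. On $\Omega$,
\[
\Psi_i(x)=\sum_b\Psi_{i,b}(x)\int_{\T^R}e\big(\theta\cdot(c(x)-b)\big)\,d\theta.
\]
By positivity, $\mathfrak M$ contributes at most $|\mathfrak M|\sum_b\Psi_{i,b}(x)\lesssim N\Psi_{i+1}(x)$ in absolute value.

For $\theta\notin\mathfrak M$, split $\Psi_{i,b}$ according to the value $b'$ of $c'=(c_\alpha)_{|\alpha|>i}$, and write the condition $c'(x)=b'$ as $\int e(\theta'\cdot(c'(x)-b'))\,d\theta'$. For fixed $b$ and $b'$, the remaining function of $x$ has Wiener norm at most $N^A$. There are $O(N^{kM})$ pairs $(b,b')$. In this way the functions $\Psi_{i,b}$ are written as superpositions of phases $e(g(x))$ with $\deg g<\ell$, of total mass $O(N^{kM+A})$. Now \eqref{eq:weyl} gives \eqref{eq:step}.
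\end{proof}

\subsection{Short averages are small at most points}

Let $\phi$ be as in Proposition~\ref{prop:test}. Put $\sigma=1/20$ and
\[
H:=\lfloor N^{\sigma/(2k)}\rfloor,\quad L:=\lfloor N^\sigma\rfloor,\quad U:=\lfloor N/L\rfloor,\quad D:=N^{2\sigma},\quad\tau:=N^{\sigma-2}.
\]
Let $I$ be the largest integer with $2^{I-1}\le N/H$. We use the scales
\[
Y_i:=2^i,\quad W_i:=Y_i^j\quad(0\le i<I),\qquad Y_I:=Y_{I-1},\quad W_I:=UY_I^j.
\]
They satisfy $1\le W_i/W_{i-1}\le N$. Since $H^j\le N^{\sigma/2}$, we also have
\begin{equation}\label{eq:topscale}
N^{k-3\sigma}\le W_I/\tau\le N^{k-\sigma}.
\end{equation}
Set $\Pi:=\Pi_{D,W_I/\tau}$. Then $\phi-\Pi\phi=\phi_0+\dots+\phi_I$, where
\[
\phi_0:=\phi-\Pi_{D,1/\tau}\phi,\qquad\phi_i:=(\Pi_{D,W_{i-1}/\tau}-\Pi_{D,W_i/\tau})\phi\quad(1\le i\le I).
\]
Each $\phi_i$ is summable in $\lambda$, and
\begin{equation}\label{eq:pieces}
|\phi_i|\lesssim D^2,\qquad\wnorm{\phi_i(\lambda,\cdot)}\lesssim D^2N^{k^4}.
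\end{equation}

The purpose of this decomposition is that every $t$ in the support of the multiplier defining $\phi_i$ satisfies
\begin{equation}\label{eq:frequency}
\|t\nu W_i\|\ge\tau\qquad\text{for all integers $\nu$ with }1\le|\nu|\le D.
\end{equation}
For $i=0$ this holds because $t$ is at distance at least $\tau$ from all fractions of denominator at most $D$. For $i\ge1$ we have $t=a/q+\beta$ with $q\le D$ and $\tau/W_i\le|\beta|\le2\tau/W_{i-1}$. Hence $\tau\le|\beta\nu W_i|\le2DN\tau\le1/(2D)$. Since $\|a\nu W_i/q\|$ is either $0$ or at least $1/D$, \eqref{eq:frequency} follows.

We write points of $\Z^\mu$ as $(z,v)$ with $z\in\Z^{24}$ and $v\in\Z^m$. Let
\[
\mathcal Z:=\{(\zeta,U\zeta):\zeta\in[L]^{12}\}\subset\Z^{24},
\]
and define the short averages
\[
\Phi_i(x):=\E_{z\in\mathcal Z}\,\phi_i\big(F_x(z,0),\,x+(z,0)\cdot y\big).
\]

\begin{lemma}\label{lem:short}
For each $0\le i\le I$, the set $\mathcal E_i=\{x\in\Z^d:|\Phi_i(x)|>N^{-\sigma}\}$ has $O(N^d/H)$ elements.
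\end{lemma}

\begin{proof}
Put $s=60kM_0$ and $Y=Y_i$.

\emph{Step 1: choosing points in a plane.}
Call a tuple $(v_1,\dots,v_s)$ of points of $[H]^m$ \emph{free} if for each $n\le s$ there is $P_n\in\Z[v]$, of degree at most $j$ and with coefficients bounded by $M_1H^j$, that vanishes at $v_1,\dots,v_{n-1}$ but not at $v_n$.

Every subset of $[H]^m$ with more than $jH^{m-1}$ points contains a free tuple. Indeed, suppose that $v_1,\dots,v_{n-1}$ have been chosen. By \eqref{eq:numerics}, vanishing at these points imposes fewer than $M_1/2$ linear equations on the $M_1$ coefficients of a polynomial. The equations have integer coefficients bounded by $H^j$. Siegel's lemma gives a nonzero solution $P_n$ of the required size. It has at most $jH^{m-1}$ zeros in $[H]^m$, so $v_n$ can be chosen.

Consequently, for every $x$,
\[
\E_{v\in[H]^m}\mathbf 1_{\mathcal E_i}\big(x+(0,Yv)\cdot y\big)\le\frac jH+N^{2\sigma s}\sum_{\text{free}}\ \prod_{n=1}^s\big|\Phi_i\big(x+(0,Yv_n)\cdot y\big)\big|^2.
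\]
The left side vanishes outside $\Omega$, and its sum over $x$ is $\#\mathcal E_i$. There are at most $H^{ms}\le N^{\sigma s}$ free tuples. It therefore suffices to show, for each of them, that
\begin{equation}\label{eq:moment}
\E_{x\in\Omega}\prod_{n=1}^s\big|\Phi_i\big(x+(0,Yv_n)\cdot y\big)\big|^2\lesssim N^{-3\sigma s-1}.
\end{equation}

\emph{Step 2: passing to a random polynomial.}
Fix a free tuple. For $P\in\Z[z,v]$ let
\[
X_n(P,x):=\E_{z\in\mathcal Z}\,\phi_i\big(P(z,Yv_n),\,x+(z,Yv_n)\cdot y\big),\qquad\Psi:=\prod_{n=1}^s|X_n|^2.
\]
The product in \eqref{eq:moment} is $\Psi(F_x,x)$. By \eqref{eq:pieces} and $2s\le M$, we have $\wnorm{\Psi(P,\cdot)}\le N^{k^5M}$. We shall prove that, uniformly in $x$,
\begin{equation}\label{eq:model}
\E_{P\in\mathcal P}\Psi(P+F_x^+,x)\lesssim N^{-4\sigma s}.
\end{equation}
Since $\sigma s=3kM_0\ge kM_0+k+1$, Lemma~\ref{lem:compare} then gives \eqref{eq:moment}.

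\emph{Step 3: proof of \eqref{eq:model}.}
Choose a Schwartz function $\rho\ge0$ on $\R$ that is at least $1$ on $[-C_1,C_1]$ and has Fourier support in $[-1,1]$. Give an integer polynomial $P$ of degree at most $k-2$, with coefficients $b_\alpha$, the weight
\[
\varpi(P):=\prod_{|\alpha|\le k-2}N^{|\alpha|-k}\rho(N^{|\alpha|-k}b_\alpha).
\]
Fix $x$ and put
\[
J_n:=\sum_P\varpi(P)\prod_{n'\le n}|X_{n'}(P+F_x^+,x)|^2.
\]
Then $J_0\lesssim1$, and the left side of \eqref{eq:model} is $O(J_s)$.

In $J_n$, expand $|X_n|^2$ as an average over pairs $z',z''\in\mathcal Z$. We claim that every pair with $z'\ne z''$ contributes zero. Granting this, \eqref{eq:pieces} gives
\[
J_n\lesssim D^4L^{-12}J_{n-1}\lesssim N^{-4\sigma}J_{n-1},
\]
and \eqref{eq:model} follows.

To prove the claim, expand the other factors as well, and apply Fourier inversion in the first variable of each $\phi_i$. The contribution of the pair becomes a superposition of sums $\sum_P\varpi(P)e(\mathcal L(P))$, where
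\[
\mathcal L(P)=t'P(z',Yv_n)-t''P(z'',Yv_n)+\mathcal L'(P).
\]
Here $t'$ satisfies \eqref{eq:frequency}, and $\mathcal L'(P)$ is a real linear combination of values $P(z,Yv_{n'})$ with $n'<n$. By Poisson summation, such a sum vanishes unless
\begin{equation}\label{eq:resonance}
\|\mathcal L((z,v)^\alpha)\|\le N^{|\alpha|-k}\qquad\text{for all }|\alpha|\le k-2.
\end{equation}

Suppose that \eqref{eq:resonance} holds. Choose a coordinate $l$ with $z'_l\ne z''_l$, taking $l\le12$ if $i<I$ and $l>12$ if $i=I$. The polynomial
\[
P^*(z,v):=(z_l-z''_l)\,Y^jP_n(v/Y)
\]
has integer coefficients and degree at most $j+1=k-2$. Since $Y$ and $|z''_l|$ are at most $N$, its coefficient of $(z,v)^\alpha$ is $O(H^jN^{k-2-|\alpha|})$. So \eqref{eq:resonance} gives $\|\mathcal L(P^*)\|\lesssim H^jN^{-2}$, and hence $\|\mathcal L(P^*)\|<\tau$ for large $N$.

On the other hand, $P^*$ vanishes at every point occurring in $\mathcal L$ except $(z',Yv_n)$. Thus
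\[
\mathcal L(P^*)=t'(z'_l-z''_l)Y^jP_n(v_n)=t'\nu W_i,
\]
where $\nu$ is an integer with $1\le|\nu|\le LM_1^2H^{2j}\le D$. This contradicts \eqref{eq:frequency} and proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:test}}

Let $\psi$ be either $\Pi\phi$ or $|\Pi\phi|^2$. We first show that
\begin{equation}\label{eq:prune}
\Big|\sum_x(\psi-\Pi_0\psi)(F(x),x)\Big|\lesssim N^{d-1}.
\end{equation}
Let $\widehat\psi(t,x)$ be the Fourier transform of $\psi$ in $\lambda$. The sum equals
\[
\int_\T(1-\chi_0(t))\sum_xw_1(x/N)\,\widehat\psi(-t,x)\,e(tF(x))\,dt,
\]
where $w_1\in C_c^\infty(\R^d)$ is $1$ on $[-C_0,C_0]^d$. Moreover
\[
\wnorm{\widehat\psi(-t,\cdot)}\le\sum_\lambda\wnorm{\psi(\lambda,\cdot)}\le N^{3k^4}.
\]
By \eqref{eq:topscale}, only those $t=a/q+uN^{-k}$ with $q\le D^2$ and $|u|\le4N^{3\sigma}$ contribute. For these we have $q(1+|u|)\le N^{1/2}$, and $q(1+|u|)>Q$ whenever $\chi_0(t)\ne1$. Lemma~\ref{lem:major} bounds the integral by $O(N^{d+3k^4}Q^{-K})$, which proves \eqref{eq:prune}.

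By \eqref{eq:topscale} we have $\Pi_0\Pi=\Pi_0$. So \eqref{eq:prune} with $\psi=\Pi\phi$ reduces the proposition to a bound for $\sum_xg(x)$, where
\[
g(x):=(\phi-\Pi\phi)(F(x),x).
\]
For $\psi=|\Pi\phi|^2$, the sup bound for the kernel of $\Pi_0$ gives
\[
|\Pi_0\psi(F(x),x)|\lesssim Q^3N^{-k}\sum_\lambda|\Pi\phi(\lambda,x)|^2\le Q^3N^{-k}\sum_\lambda|\phi(\lambda,x)|^2\lesssim Q^3.
\]
Together with \eqref{eq:prune}, this shows that $\|g\|_{\ell^2}^2\lesssim Q^3N^d$.

The function $\Phi=\Phi_0+\dots+\Phi_I$ is an average of translates of $g$ and is supported in $\Omega$. Hence $\sum\Phi=\sum g$ and $\|\Phi\|_{\ell^2}\le\|g\|_{\ell^2}$. By Lemma~\ref{lem:short}, $|\Phi|\lesssim N^{-\sigma}\log N$ outside a set of $O(N^dH^{-1}\log N)$ points. Applying the Cauchy--Schwarz inequality on that set, we obtain
\[
\Big|\sum_xg(x)\Big|\lesssim N^{d-\sigma}\log N+N^dQ^{3/2}H^{-1/2}(\log N)^{1/2}\lesssim N^{d-2\gamma},
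\]
because $\frac3{2k^2}-\frac1{80k}<-\frac1{100k}$ for large $k$. \qed

\section{The main term is bounded for $1+1/k\le p\le k^3$}\label{sec:main}

For $(a,q)=1$, $b\in\Z^d$, $u\in\R$ and $\xi\in\R^d$, let
\begin{align*}
G(a,q,b)&:=q^{-d}\sum_{x\bmod q}e\Big(\frac{aF(x)+b\cdot x}q\Big),\\
\mathcal I(u,\xi)&:=\int_{\R^d}w(x)e(uF(x)+x\cdot\xi)\,dx.
\end{align*}
The singular series and singular integral are
\begin{equation}\label{eq:singular}
\Ser(\lambda):=\sum_{q\ge1}\sideset{}{^*}\sum_aG(a,q,0)e(-a\lambda/q),\qquad\Int:=\int_\R\mathcal I(u,0)e(-u)\,du.
\end{equation}
In this section $\lambda$ runs over all sufficiently large integers.

\begin{theorem}\label{thm:mainterm}
Let $1+1/k\le p\le k^3$.
\begin{enumerate}
\item The operator $f\mapsto\sup_\lambda|C_\lambda f|$ is bounded on $\ell^p(\Z^d)$.
\item We have $\widehat{C_\lambda}(0)=\Ser(\lambda)\Int+O(N^{-1})$ and $\Ser(\lambda)=O(1)$.
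\item For a fully ergodic action and $f\in L^p(X)$, we have $C_\lambda f-\Ser(\lambda)\Int\int f\to0$ almost everywhere.
\end{enumerate}
\end{theorem}

The bounds for $G$ and $\mathcal I$ used in \cite{Bir,Mag} come from Weyl differencing and are too weak under \eqref{eq:rank}. We use the following substitute.

\begin{lemma}[Local estimates]\label{lem:local}
For any fixed $w\in C_c^\infty(\R^d)$, uniformly in $a$, $b$ and $\xi$,
\[
|G(a,q,b)|\lesssim q^{-K}\qquad\text{and}\qquad|\mathcal I(u,\xi)|\lesssim(1+|u|)^{-K}.
\]
\end{lemma}

Bounds for complete sums of this kind are studied in connection with Igusa's conjecture; see \cite{Ngu}. Our exponent is not sharp, but one short argument gives both estimates with the uniformity we need. We postpone it to the end of the section.

\subsection{Deduction of Lemma~\ref{lem:major} and Theorem~\ref{thm:mainterm} from Lemma~\ref{lem:local}}

Let $h=q(1+|u|)$, and consider the kernels
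\[
S_r^{a/q,u}(x):=r^{-d}w(x/r)\,e\big(aF(x)/q+uF(x/r)\big).
\]
By Poisson summation, the Fourier transform of this kernel is
\[
\sum_{b\in\Z^d}G(a,q,b)\,\mathcal I(u,r(\xi-b/q)).
\]
Integration by parts gives, for every $J$,
\begin{equation}\label{eq:decay}
|\mathcal I(u,\xi)|\lesssim_J(1+|u|)^J|\xi|^{-J}.
\end{equation}
Let $\eta$ be smooth, with $\mathbf 1_{[-1/8,1/8]^d}\le\eta\le\mathbf 1_{[-1/4,1/4]^d}$. For $r\ge h^2$ and every $J$, it follows that
\begin{equation}\label{eq:poisson}
\widehat{S_r^{a/q,u}}(\xi)=\sum_{b\in\Z^d}G(a,q,b)\,\eta(q\xi-b)\,\mathcal I(u,r(\xi-b/q))+O_J(r^{-J}).
\end{equation}
At most one term of the sum is nonzero. Taking $r=N$ and $w=w_1$, we obtain Lemma~\ref{lem:major}.

Let $S_*^{a/q,u}f$ be the supremum of $|S_r^{a/q,u}f|$ over $r\ge h^2$ with $r^k\in\N$. We claim that
\begin{equation}\label{eq:maxpiece}
\|S_*^{a/q,u}f\|_{\ell^p}\lesssim h^{-3}\|f\|_{\ell^p}\qquad(1+1/k\le p\le k^3).
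\end{equation}

First consider the multipliers $\mathcal I(u,r\xi)$ on $\R^d$. Write $\mathcal I(u,\xi)=\mathcal I(u,0)\eta(\xi)+\mathcal I_0(\xi)$ and $\mathcal I_1=\xi\cdot\nabla\mathcal I_0$. The first term is controlled by the Hardy--Littlewood maximal function. Lemma~\ref{lem:local} and \eqref{eq:decay} also apply to $\nabla_\xi\mathcal I$. We use the lemma for $|\xi|\le1$, and its geometric mean with the case $J=4$ of \eqref{eq:decay} for $|\xi|>1$. This gives
\[
|\mathcal I_0(\xi)|+|\mathcal I_1(\xi)|\lesssim(1+|u|)^{2-K/2}\min\{|\xi|,|\xi|^{-1}\}.
\]
If $f_{n,r}$ denotes the result of applying the multiplier $\mathcal I_n(r\xi)$ to a Schwartz function $f$, then $\sup_r|f_{0,r}|^2\le2\int_0^\infty|f_{0,r}f_{1,r}|\,dr/r$. By Plancherel's theorem, the maximal operator of the multipliers $\mathcal I(u,r\xi)$ has norm $O((1+|u|)^{2-K/2})$ on $L^2(\R^d)$.

The sum in \eqref{eq:poisson} is the product of two multipliers. The first does not depend on $r$ and is $O(q^{-K})$. The second is
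\[
\sum_b\eta(q\xi-b)\,\mathcal I(u,r(\xi-b/q)).
\]
The transference principle of \cite[Corollary 2.1]{MSW} says that periodizing over $q^{-1}\Z^d$ a vector-valued multiplier supported in $q^{-1}[-\frac12,\frac12]^d$ gives a multiplier on $\Z^d$ whose norm is at most a constant, independent of $q$, times its norm on $\R^d$. We apply it to the second factor, and we sum the error terms in \eqref{eq:poisson} over $r$. The result is
\[
\|S_*^{a/q,u}\|_{\ell^2\to\ell^2}\lesssim h^{2-K/2}.
\]
Also, $S_*^{a/q,u}f$ is bounded pointwise by a fixed multiple of the Hardy--Littlewood maximal function of $f$. Since $K\ge k^{20}$, interpolation with the weak $(1,1)$ and $\ell^\infty$ bounds proves \eqref{eq:maxpiece}.

Substituting $t=a/q+ur^{-k}$ in \eqref{eq:mainterm} gives
\begin{equation}\label{eq:expand}
C_\lambda=\sum_{q\le Q}\sideset{}{^*}\sum_a\int_\R\chi\Big(\frac{uN^k}{Qr^k}\Big)e(-a\lambda/q-u)\,S_r^{a/q,u}\,du.
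\end{equation}
In this expression $h\lesssim Q^2$, so $r\ge h^2$. Hence
\begin{equation}\label{eq:dominate}
\sup_\lambda|C_\lambda f|\le\sum_{q\ge1}\sideset{}{^*}\sum_a\int_\R S_*^{a/q,u}f\,du,
\end{equation}
and \eqref{eq:maxpiece} proves (1).

For (2), insert \eqref{eq:poisson} with $\xi=0$ into \eqref{eq:expand}. The cutoffs in $q$ and $u$ affect only terms with $h>Q$. By Lemma~\ref{lem:local}, removing them costs $O(Q^{3-K})$, and the series for $\Ser$ converges absolutely and uniformly.

For (3), we use the pointwise ergodic theorem for dilates of a box with a vertex at the origin \cite[Chapter 6]{Kre}. Apply it to $f$, to $|f|$ and to their translates, for each group $q\Z^d$ and each rational box. Approximating by step functions, we find a single null set outside of which
\[
r^{-d}\sum_{x\equiv b\bmod q}g(x/r)f(T^{-x}\omega)\longrightarrow q^{-d}\int_{\R^d}g\int_Xf
\]
for all $q$, $b$ and $g\in C_c(\R^d)$. Outside this null set,
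\[
S_r^{a/q,u}f(\omega)\longrightarrow G(a,q,0)\,\mathcal I(u,0)\int_Xf\qquad\text{for all }a,q,u.
\]
By Calder\'on's transference principle \cite{Cal}, \eqref{eq:maxpiece} holds on $L^p(X)$. So the right side of \eqref{eq:dominate} is finite almost everywhere. Dominated convergence in \eqref{eq:expand} now gives (3). \qed

\subsection{Proof of the local estimates (Lemma~\ref{lem:local})}

Both estimates reduce to a bound for sublevel sets.

\begin{lemma}\label{lem:sublevel}
Let $G_1,\dots,G_B$ be integral forms of degree $k-1$ in $B$ variables with no common nontrivial complex zero. Let $g=(g_1,\dots,g_B)$, where $\deg(g_i-G_i)<k-1$.
\begin{enumerate}
\item If $g$ has integer coefficients and $q\in\N$, then the proportion of $x\bmod q$ with $g(x)\equiv0\bmod q$ is $O(q^{-3K})$.
\item If $g$ has real coefficients of size $O(1)$ and $q\ge1$, then the points $x$ of a fixed cube with $|g(x)|\le1/q$ have measure $O(q^{-3K})$.
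\end{enumerate}
The constants are uniform in the lower order terms of $g$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of solutions in $[R]^B$ in case (1), and in $R^{-1}[R]^B$ in case (2). Here $R=\lfloor cq^{1/(4k)}\rfloor$ for a small constant $c$, and we may assume that $R\ge1$. We show that $\#\Sigma\lesssim R$. Translating $x$ changes only the lower order terms, so averaging over translates then gives the bound $O(R^{1-B})=O(q^{-3K})$.

By the Nullstellensatz there are integers $\Delta\ge1$ and $\nu\ge k$ such that, whenever $|\beta|\ge\nu$, the monomial $\Delta x^\beta$ is a combination of the $G_i$ whose coefficients are integral forms of degree $|\beta|-k+1$ with bounded coefficient sums. Substitute $G_i=g_i-(g_i-G_i)$ and use induction on the degree. For $|\beta|\le E$ we obtain
\begin{equation}\label{eq:reduce}
\Delta^Ex^\beta=\sum_\alpha\sum_{|\beta'|<\nu}a_{\alpha,\beta'}\,g^\alpha x^{\beta'}.
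\end{equation}
In case (1) the $a_{\alpha,\beta'}$ are integers. In case (2) they satisfy $\sum|a_{\alpha,\beta'}|\le C^E$. Here and below, $C$ is independent of $E$, $R$ and $q$.

Let $n(E)$ be the dimension of the space of functions on $\Sigma$ given by polynomials of degree at most $E$. We claim that
\begin{equation}\label{eq:doubling}
n(2kl)\le2n(kl)\qquad(l\ge\nu).
\end{equation}
Suppose not, and put $E=2kl$ and $n=n(E)\le C^E$. Choose $n$ monomials of degree at most $E$ and $n$ points of $\Sigma$ whose evaluation matrix has nonzero determinant $\mathcal D$.

Multiply each row by $\Delta^E$, and split it by \eqref{eq:reduce} into the terms with $|\alpha|<l$ and those with $|\alpha|\ge l$. The first part has degree at most $kl$, so it lies in a space of dimension less than $n/2$. When we expand the determinant by multilinearity, every nonzero term therefore uses the second part in more than $n/2$ rows. On $\Sigma$, the second part is divisible by $q^l$ in case (1). In case (2) it is at most $C^Eq^{-l}$, while the first part is at most $C^E$. The two cases give, respectively,
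\[
q^{ln/2}\le\Delta^{En}|\mathcal D|\le(CR)^{En}\qquad\text{and}\qquad R^{-En}\le|\mathcal D|\le C^{En}q^{-ln/2}.
\]
Either way $q\le(CR)^{4k}$, which is false if $c$ is small. This proves \eqref{eq:doubling}.

Iterating \eqref{eq:doubling} gives $n(E)\lesssim E$ for $E\ge1$. By Lagrange interpolation, $\#\Sigma=n(BR)\lesssim R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
By Bertini's theorem, $F$ is nonsingular on some rational subspace of dimension $B$. After a change of variables in $GL_d(\Z)$, we may write $x=(x',x'')$ with $x'$ of length $B$ and $F(x',0)$ nonsingular. Fix $x''$. We apply Lemma~\ref{lem:sublevel} with $G_i=\partial_iF(x',0)$.

For $G$, we must bound the mean of $e(P(x')/q)$, where $P$ is an integer polynomial with leading form $aF(x',0)$. Write $q=q_1q_2$ with $q_1$ squarefree, $q_2$ squarefull and $(q_1,q_2)=1$. The mean factors into means of the same type modulo $q_2$ and modulo the primes dividing $q_1$.

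For all large primes $\mathfrak p$, Deligne's theorem \cite[Th\'eor\`eme 8.4]{Del} bounds the mean modulo $\mathfrak p$ by $(k-1)^B\mathfrak p^{-B/2}$. So $q_1$ contributes $O(q_1^{-B/4})$.

Let $q_3$ be the largest integer with $q_3^2\mid q_2$, so that $q_3\ge q_2^{1/3}$. Averaging over translations of $x'$ by multiples of $q_2/q_3$ restricts the sum to those $x'$ with $\nabla P(x')\equiv0\bmod q_3$. After multiplying by the inverse of $a$, we may apply Lemma~\ref{lem:sublevel}(1). So $q_2$ contributes $O(q_3^{-3K})=O(q_2^{-K})$.

For $\mathcal I$, we may assume that $|u|\ge1$. The gradient of the phase in $x'$ is $ug(x')$, where $g=\nabla_{x'}F+\xi'/u$. If $|\xi'/u|$ exceeds a suitable constant, integration by parts gives rapid decay. Otherwise $g$ has bounded coefficients, and we insert the cutoff $\eta(|u|^{1/3}g(x'),0)$. By Lemma~\ref{lem:sublevel}(2), this part of the integral is $O(|u|^{-K})$. On the complementary part $|g|\gtrsim|u|^{-1/3}$, and each integration by parts gains a factor $|u|^{-1/3}$.
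\end{proof}

\section{Proofs of Theorems~\ref{thm:max} and \ref{thm:erg}}\label{sec:proofs}

Let $\good$ be the set of sufficiently large $\lambda$ that admit a decomposition \eqref{eq:AF}. Summing the number of exceptions over dyadic scales gives \eqref{eq:exceptional}. Evaluating the Fourier transform of \eqref{eq:AF} at $0$ and using Theorem~\ref{thm:mainterm}(2) gives \eqref{eq:count}. Since the kernel $A_\lambda$ is nonnegative, it follows that
\begin{equation}\label{eq:mass}
\|A_\lambda\|_{\ell^1}\lesssim1\qquad(\lambda\in\good).
\end{equation}

\begin{proposition}\label{prop:error}
Let $\radii\subset\good$ have density-parameter at most $\delta$, and let $p\le k^3$ satisfy \eqref{eq:range}. Then
\[
\sum_{\lambda\in\radii}\|(A_\lambda-C_\lambda)f\|_p^p\lesssim\|f\|_p^p,
\]
both on $\Z^d$ and for any measure preserving action.
\end{proposition}

\begin{proof}
From \eqref{eq:mainterm} we have $\|C_\lambda\|_{\ell^1}\lesssim Q^3$. So \eqref{eq:AF} and \eqref{eq:mass} give $\|E''_\lambda\|_{\ell^1}\lesssim Q^3$, and this bounds the operator $E''_\lambda$ on $L^1$ and $L^\infty$. By the spectral theorem, its norm on $L^2$ is at most $N^{-k^4}$. Both $p$ and its dual exponent are at most $k^3$, so the Riesz--Thorin theorem gives
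\[
\|E''_\lambda\|_{p\to p}\lesssim Q^3N^{-2k}\le N^{-\gamma}.
\]
We also have $\|E'_\lambda\|_{p\to p}\le N^{-\gamma}$. Each dyadic scale contains $O(N^\delta)$ elements of $\radii$, and $\sum_NN^{\delta-\gamma p}$ converges because $p>\delta/\gamma=200k\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
For $p\le k^3$, apply Theorem~\ref{thm:mainterm}(1) and Proposition~\ref{prop:error} to
\[
M_\radii f\le\sup_\lambda|C_\lambda f|+\Big(\sum_{\lambda\in\radii}|(A_\lambda-C_\lambda)f|^p\Big)^{1/p}.
\]
This covers $p=k^3$, since $k^3>200k^2$. For larger $p$, interpolate with the $\ell^\infty$ bound given by \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
We have already proved \eqref{eq:count}. Since $X$ is a probability space, we may assume that $p\le k^3$. Proposition~\ref{prop:error} shows that $(A_\lambda-C_\lambda)f\to0$ almost everywhere along $\radii$. Theorem~\ref{thm:mainterm}(3) completes the proof.
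\end{proof}

\begin{proof}[Proofs of the corollaries]
A lacunary set has density-parameter at most $\delta$ for every $\delta>0$, which gives Corollary~\ref{cor:lacunary}.

For Corollary~\ref{cor:definite}, take $w=1$ on $\{F=1\}$. By Fourier inversion and the coarea formula, $\Int=\int_{F=1}|\nabla F|^{-1}\,dS>0$. The real function $\Ser$ is a uniform limit of periodic functions of mean $1$, so $\Ser\ge1/2$ on some arithmetic progression $\Gamma$. Let $\Gamma'$ consist of the large elements of $\Gamma\cap\good$. The average in the corollary is $A_\lambda f/A_\lambda1$, so the result follows from Theorem~\ref{thm:erg}.
\end{proof}

\section{Explicit ranges, and the connection to Birch's theorem}\label{sec:ranges}

It remains to verify \eqref{eq:numerics}. We have
\begin{align*}
\frac{M_0}{M_1}&=\prod_{i=1}^{24}\frac{k-\kappa-1+m+i}{m+i}\ \prod_{i=1}^m\frac{k-\kappa-1+i}{k-3+i}\\
&\le\Big(1+\frac km\Big)^{24}\exp\Big(-\frac{m(\kappa-2)}{k+m}\Big)\le k^{12-14+o(1)}
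\end{align*}
as $k\to\infty$. This gives the first inequality. For the second, the bound $\binom n\mu\le(3n/\mu)^\mu$ gives $M\le k^{(1+o(1))\sqrt k}$. Hence
\[
k^72^\kappa M^3\le k^{(7\log2+3+o(1))\sqrt k},
\]
and $7\log2+3<8$. Thus \eqref{eq:numerics} holds for $k\ge k_0$.

\begin{remark}
Planes of dimension $m$ cost about $k^{O(m)}$ variables. They reduce the degree to about $(k/m)\log k$, and Weyl differencing in that degree costs $k^{O(k/m)}$ variables. Balancing the two costs explains the square root in \eqref{eq:rank}. We have not optimized the constants, and \eqref{eq:rank} is weaker than Birch's condition only when the degree is large.
\end{remark}

\begin{remark}
Our argument says nothing about any prescribed level. Proving \eqref{eq:count} for every $\lambda$ would give Birch's asymptotic formula for $F(x)=\lambda$ in subexponentially many variables, and we do not obtain this. The restriction $p>200k^2$ is the quotient $k/\gamma$ in the union bound. Here $\gamma$ has size $1/k$ because the values $P_n(v_n)$ in Lemma~\ref{lem:short}, which may be as large as $H^{2j}$, must stay below a small power of $N$. For nonsingular forms in sufficiently many variables the expected range is $p>\frac d{d-k}$, with no exceptional levels; see \cite{Hug2,CH}.
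\end{remark}

\end{document}
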